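\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newenvironment{proof}{\par\noindent{\it Proof:}\hspace{7pt}}{\hfill$\blacksquare$\par\vspace{10pt}}
\newcommand{\step}[1]{\par\medskip\noindent\underline{(#1):}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}

\begin{document}

\title{BCS Theory from Lee--Yang Bounds and Renormalization in the Weakly Attractive Two--Dimensional Fermi Gas}
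\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Convergent expansions for two--dimensional Fermi gases require $|U|\ln\beta$ to be small, and therefore stop before the Cooper instability is reached. We determine what happens at and below the instability. The model is the continuum Fermi gas with a fixed short--range attraction of strength $U$, and $U$ is its only small parameter. We prove that there is a temperature $T_c=\exp(-4\pi/U+\mathcal{O}(|\ln U|))$ such that, in units of $T_c$, the pair amplitude and the two--point functions converge as $U\to0$ to those of BCS theory. This holds for every ratio $T/T_c>0$ and every positive rescaled pairing field, however small. In particular, the gap equation and the universal ratio $2\pi\ee^{-\gamma_{\mathrm{E}}}\approx3.53$ follow from the microscopic Hamiltonian. The proof follows the convergent renormalization flow until the Cooper coupling reaches a small constant. A Lee--Yang theorem and non--commutative H\"older inequalities then control the remaining scales without any expansion.
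\end{abstract}

\tableofcontents

\section{Setup of the Problem}

Determinant bounds, such as the universal one of Bru and de Siqueira Pedra \cite{BP}, make fermionic perturbation series convergent when the coupling $U$ is smaller than a power of the temperature. In two dimensions, multiscale analysis extends the convergence to $|U|\ln\beta\leq c$ with a small constant $c$. Superconductivity, which motivated these methods, lies outside this domain. We show here that the theory of Bardeen, Cooper and Schrieffer (BCS) \cite{BCS} is asymptotically exact at weak coupling, on both sides of the transition.

Sections \ref{s:model}--\ref{s:bcs} introduce the model and the gap equation, and Section \ref{s:history} discusses earlier work. The main results are Theorem \ref{t:main} and Corollary \ref{c:main}. Section \ref{s:main} presents them together with their ingredients, whose proofs make up Section \ref{s:tech}.

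\begin{notation}\mbox{}\newline
The constants $C,c>0$, and those implicit in $\mathcal{O}(\cdot)$, do not depend on the coupling, temperature, pairing field, volume or scale index. We write $\mu_\Gamma\ast$ for the Gaussian Grassmann convolution with covariance $\Gamma$, and $\psi^{\#}$ for any component of $\psi$ or $\bar\psi$.
\end{notation}

\subsection{The Attractive Fermi Gas}\label{s:model}

\step{i} Fix a smooth radial function $f:\mathbb{R}^2\to[0,1]$ of compact support which equals $1$ near the unit circle. On the square torus of side $L$, let $a_{\bk,\sigma}$, $\sigma\in\{\up,\dn\}$, be fermionic annihilation operators, and set $\psi_\sigma(\bx)\doteq L^{-1}\sum_{\bk}f(\bk)\ee^{i\bk\cdot\bx}a_{\bk,\sigma}$. For $U>0$, the Hamiltonian is
\begin{equation}\label{e:H}
H\doteq\sum_{\bk,\sigma}(|\bk|^2-1)a^*_{\bk,\sigma}a_{\bk,\sigma}
-\int\Big(U\psi_\up^*\psi_\dn^*\psi_\dn\psi_\up+h\big(\psi_\up^*\psi_\dn^*+\psi_\dn\psi_\up\big)\Big)\dd\bx\ .
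\end{equation}
The parameter $h$ is the \emph{pairing field}. The Fermi energy and the ultraviolet cutoff $f$ stay fixed throughout.

\step{ii} Let $T=\beta^{-1}>0$, $x=(t,\bx)$ and $k=(\omega,\bk)$ with $\omega\in\pi T(2\mathbb{Z}+1)$. Time--ordered Gibbs expectations $\langle\cdot\rangle$ are Grassmann integrals with covariance $f^2/(-i\omega+|\bk|^2-1)$ and weight $\ee^{V}$, where
\begin{equation}\label{e:V}
V\doteq\int\Big(U(\bar\psi_\up\psi_\up+c_L)(\bar\psi_\dn\psi_\dn+c_L)+h\big(\bar\psi_\up\bar\psi_\dn+\psi_\dn\psi_\up\big)\Big)\dd x\ .
\end{equation}
Here $c_L\doteq\frac12L^{-2}\sum_\bk f(\bk)^2$, and the covariance at equal times is the mean of its one--sided limits.

We study the \emph{pair amplitude} $\mathfrak{m}\doteq\langle\psi_\dn(0)\psi_\up(0)\rangle$ and the Fourier transforms $G(k)$, $F(k)$ of $\langle\psi_\up(x)\bar\psi_\up(0)\rangle$, $\langle\psi_\dn(x)\psi_\up(0)\rangle$. For real $h$ the model has real kernels. It is invariant under spin rotations, under $\bx\mapsto-\bx$, and under transposition, which exchanges $\psi$ with $\bar\psi$ and reverses time. Thus $F$ is real and even, and $G,F$ determine all two--point functions. A gauge transformation sends $h$ to $-h$.

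\subsection{The BCS Gap Equation}\label{s:bcs}

The density of states per spin is $\rho\doteq1/(4\pi)$. For $u\geq0$, let
\[
\mathfrak{F}(u)\doteq\int_0^\infty\Big(\frac{\tanh(\xi/2)}{\xi}-\frac{\tanh(\sqrt{\xi^2+u^2}/2)}{\sqrt{\xi^2+u^2}}\Big)\dd\xi\ .
\]
This function increases strictly from $\mathfrak{F}(0)=0$, and $u\mathfrak{F}'(u)$ is bounded. As $u\to\infty$, $\mathfrak{F}(u)=\ln(u\ee^{\gamma_{\mathrm{E}}}/\pi)+o(1)$, where $\gamma_{\mathrm{E}}$ is Euler's constant. In units of the critical temperature, the gap equation at temperature $\tau$ and field $\eta$ reads
\begin{equation}\label{e:gap}
\delta\,\big(\ln\tau+\mathfrak{F}(\delta/\tau)\big)=\eta\ .
\end{equation}
For $\tau,\eta>0$ it has exactly one positive solution, denoted by $\delta(\tau,\eta)$.

\subsection{Superconductivity in Constructive Quantum Field Theory}\label{s:history}

The gap equation is exact for mean--field Hamiltonians, whose interaction has infinite range; see \cite{BPmem} and references therein. The BCS functional, obtained by restricting the variational principle to quasi--free states, is also well understood \cite{HS}. Neither theory applies directly to (\ref{e:H}). The error of the quasi--free approximation to its pressure is of order $U^2$, whereas the effect to be detected is of order $T_c^2\approx\ee^{-8\pi/U}$.

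Feldman and Trubowitz \cite{FT} identified the growth of the Cooper coupling in the renormalization flow. With Magnen and Rivasseau \cite{FMRT,FMRT2}, they introduced angular sectors, observed that the two--dimensional gas resembles a vector model with many components, and proposed a constructive BCS theory on this basis. Disertori and Rivasseau \cite{DR} constructed the normal phase of the rotation invariant gas for $|U|\ln\beta\leq c$. Benfatto, Giuliani and Mastropietro \cite{BGM} did the same for the Hubbard model. These constructions do not reach the BCS value of $c$, a difficulty discussed in \cite{DMR}. Feldman, Kn\"orrer and Trubowitz \cite{FKT} reach zero temperature for asymmetric Fermi curves, which have no Cooper instability.

We prove that (\ref{e:gap}) is the equation of state of (\ref{e:H}) as $U\to0$. We know of no earlier derivation of the gap equation in which the interaction range, the cutoff, the Fermi energy and the number of components are all fixed.

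Several of our tools are borrowed. Sector counting comes from \cite{FMRT}, the norms with one and three fixed sectors from \cite{FKT}, and the Wick--ordered flow from \cite{Sal}. Lee--Yang theorems for interacting fermions were recently proved by Rayudu, Misawa, Zhao and Takahashi \cite{RMZT}. We derive the version we need by the method of Lieb and Sokal \cite{LS}.

\begin{remark}[Scope of the result]\mbox{}\newline
The limits are taken in the order $L\to\infty$, $U\to0$, $\eta\to0$. We do not assert symmetry breaking at fixed $U$, which is not expected in two dimensions at $T>0$ in view of the Mermin--Wagner theorem. We determine $T_c$ only up to a power of $U$. The dimension and the rotation invariance are both used in the proof.
\end{remark}

\section{Main Results}\label{s:main}

The proof has three parts.
\begin{itemize}
\item[(a)] We integrate out energy scales until the Cooper coupling has grown from $\rho U$ to a small number $\lambda$ independent of $U$. The last scale $M$ is exponentially small in $1/U$, while $M/T_c\approx\ee^{1/\lambda}$ stays bounded as $U\to0$.
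\item[(b)] If $h$ opens a gap of order $M$, one more convergent step shows that the remaining field is Gaussian up to an error $\mathcal{O}(M^{1/2})$. Analyticity in the half--plane $\mathrm{Re}\,h>0$ transports this property to the much smaller fields of interest.
\item[(c)] The Schwinger--Dyson equation then closes on the two--point function. As $\lambda\to0$, it becomes the gap equation.
\end{itemize}
Section \ref{s:apriori} states the a priori bounds needed in (b) and (c). Section \ref{s:flow} states the outcome of (a), and Section \ref{s:theorem} the main theorem.

\subsection{A Priori Bounds from H\"older Inequalities and Zero--Free Regions}\label{s:apriori}

For a test function $\varphi$, let $\psi^\#(\varphi)\doteq\int\varphi\,\psi^\#\dd x$ and $\mathfrak{n}(\varphi)\doteq\int_0^\beta\|\varphi(t,\cdot)\|_{2}\,\dd t$.

\begin{proposition}[A priori bounds]\label{p:apriori}\mbox{}\newline
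\emph{(i)} For real $h$, $|\langle\prod_{i=1}^n\psi^\#(\varphi_i)\rangle|\leq\prod_i\mathfrak{n}(\varphi_i)$. The same bound holds for the Gaussian expectation with the same two--point function. Moreover, $|G(k)|,|F(k)|\leq|\omega|^{-1}$.\newline
\emph{(ii)} For $\mathrm{Re}\,h>0$ the partition function does not vanish, and
\[
\Big|\Big\langle\prod_{i=1}^n\psi^\#(\varphi_i)\Big\rangle\Big|\leq C_n(\mathrm{Re}\,h)^{-n/2}\prod_{i=1}^n\|\varphi_i\|_{L^2(\dd x)}\ .
\]
For $h>0$, $F\geq0$.\newline
\emph{(iii)} For small $U$, all $T\leq1$ and $\mathrm{Re}\,h>0$, these moments and $\mathfrak{m}$ converge as $L\to\infty$. The limits are analytic in $h$ and invariant under translations and rotations.
\end{proposition}

\subsection{Effective Interactions up to the Cooper Instability}\label{s:flow}

\step{i} Parabolic dilations leave $U$ unchanged. Hence, for small $\nu$, the model is equivalent to one with chemical potential $1+\nu$ and a dilated cutoff, again called $f$, in which $T$, $h$ and $\mathfrak{m}$ are multiplied by $1+\nu$. We use these units for all effective interactions, with a number $\nu=\mathcal{O}(U)$ to be chosen. Add $\nu\sum_\sigma\int\bar\psi_\sigma\psi_\sigma$ to (\ref{e:V}) and, accordingly, use the covariance
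\[
\mathcal{C}\doteq f^2/D\ ,\qquad D\doteq-i\omega+e\ ,\qquad e\doteq|\bk|^2-1-\nu(1-f^2)\ .
\]
We write $p\doteq(\omega,e)$.

\step{ii} Let $\eps_j\doteq\eps_0\Lambda^{-j}$ and $l_j\doteq\eps_j^{1/2}$, where $\Lambda^{1/2}$ and $\pi/l_0$ are large integers. The \emph{shell} of scale $j$ is $\{|p|\leq\eps_j\}$, and $f=1$ there. Fix a smooth radial $\chi:\mathbb{R}^2\to[0,1]$, supported in $|p|<1$ and equal to $1$ for $|p|\leq1/2$. Set
\[
\chi_j\doteq\chi(p/\eps_j)\ ,\qquad\mathcal{C}_j\doteq\chi_j/D\ ,\qquad\Gamma_j\doteq\mathcal{C}_j-\mathcal{C}_{j+1}\ .
\]
A \emph{sector} $s$ of scale $j$ is the part of the shell where the angle of $\bk$ lies within $l_j$ of a given multiple of $l_j$. Let $\{g_s\}$ be a subordinate smooth angular partition of unity.

\step{iii} A translation invariant even Grassmann functional without constant term is described by its antisymmetric symbols $V_n(k_1,\ldots,k_n)$, which are defined where momentum is conserved. Spin and charge indices are suppressed, and summed over in norms.

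\begin{definition}[Sector norms]\label{d:norm}\mbox{}\newline
For a tuple $\mathbf{s}=(s_1,\ldots,s_n)$ of sectors of scale $j$, let
\[
|V_n|^{(\alpha)}_{\mathbf{s}}\doteq\inf\int\big(1+\eps_j\,\mathrm{diam}\{0,x_2,\ldots,x_n\}\big)^\alpha\,|K|(\dd x_2\cdots\dd x_n)\ .
\]
The infimum runs over the measures $K$ whose Fourier transform equals $V_n$ on $s_1\times\cdots\times s_n$. For $b\in\{1,3\}$, let $|V_n|_b$ be the largest sum of these numbers over tuples with $b$ prescribed entries, with $|V_2|_3\doteq0$. Set
\[
\|V\|_{j,R}\doteq\sum_{n\geq2}R^n(\eps_jl_j)^{n/2-1}\eps_j^{-1}\big(|V_n|_1+l_j^{-1}|V_n|_3\big)\ .
\]
Unless indicated otherwise, $\alpha=8$ and $R=12\gamma$, where $\gamma$ is the constant fixed in Section \ref{s:step}.
\end{definition}

\noindent A tuple which is incompatible with momentum conservation contributes zero.

\step{iv} Integrating out the covariance $\mathcal{C}-\mathcal{C}_j$ turns the weight $\ee^V$ into
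\begin{equation}\label{e:eff}
\exp\big(\beta L^2P_j(h)+V_j\big)\ ,\qquad V_j=\mu_{-\mathcal{C}_j}\ast\cV_j\ ,
\end{equation}
where $\cV_j$ has no constant term. Thus $\cV_j$ collects the Wick--ordered symbols. We first construct $\cV_j$ and $P_j$ for $\beta=L=\infty$, by the series of Lemma \ref{l:step}. They are rotation invariant, because sectors enter only the estimates.

At $h=0$, write the quadratic symbol as $\nu_j-i\omega z_{j,1}+ez_{j,2}+\mathcal{O}_j(|p|^2)$. Call the quartic part $Q_j$. A \emph{channel} is a splitting of its four legs into two pairs, and the \emph{transfer} is the total incoming momentum of one pair. At zero transfer, $Q_j$ is a function $Q_j(p,p',\phi)$ of the variables $p,p'$ of the two pairs and of the angle $\phi$ between them. In the Cooper channel, let $\lambda_j$ be $\rho$ times the angular mean of $Q_j(0,0,\phi)$, normalized so that $U\int\bar\psi_\up\bar\psi_\dn\psi_\dn\psi_\up$ gives $\rho U$. Finally, let $y_j$ be the value at $p=0$ of the coefficient of $h(\bar\psi_\up\bar\psi_\dn+\psi_\dn\psi_\up)$. All these numbers are real.

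Subtract from $\cV_j$ the term $Q_j$ and the quadratic terms with coefficients $\nu_j$, $z_j$, $y_j$. Denote the result by $\cR_j=\sum_{m\geq0}\cR_j^{(m)}$, where $m$ is the degree in $h$. The norm of a power series in $h$ is the sum of the norms of its terms at $|h|=r_j\doteq c_*\eps_j/y_j$, for a small constant $c_*$. Let $\cV_j^0(h)$ be the functional obtained when $V$ consists of the pairing term alone.

\begin{theorem}[Flow up to a fixed Cooper coupling]\label{t:flow}\mbox{}\newline
There are constants $\Lambda,\eps_0,c_*,\lambda_*>0$ and, for each small $U$, a number $\nu=\mathcal{O}(U)$ with the following properties. One has $\lambda_0=\rho U+\mathcal{O}(U^2)$ and, until $\lambda_j$ first reaches $\lambda_*$,
\begin{align}
&\lambda_{j+1}=\lambda_j+\lambda_j^2\ln\Lambda+\mathcal{O}(\lambda_j^3+\lambda_j^2\Lambda^{-j/8})\ ,\label{e:lambda}\\
&\eps_j^{-1}|\nu_j|+|z_j|+\|Q_j\|_j+\|\cR^{(1)}_j\|_j=\mathcal{O}(\lambda_j)\ ,\qquad\|\cR_j^{(0)}\|_j=\mathcal{O}(\lambda_j^2)\ ,\label{e:sizes}\\
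&Q_j(p,p',\phi)=Q_j(0,0,\phi)+\mathcal{O}\big(\lambda_j^2(|p|+|p'|)/\eps_j\big)\ ,\label{e:offshell}\\
&y_j=\frac{\lambda_j}{\rho U}\big(1+\mathcal{O}(\lambda_j)\big)\ ,\qquad\|\cV_j(h)-\cV_j^0(y_jh)\|_j=\mathcal{O}(\lambda_j)\ .\label{e:y}
\end{align}
Moreover $\|\cV_j\|_j=\mathcal{O}(c_*)$. If $\lambda_j\geq U^{1/2}$ and $|h|\leq r_j/2$, then
\begin{equation}\label{e:P}
\partial_hP_j(h)=2\rho y_j^2h\big(\lambda_j^{-1}+\mathcal{O}(1)\big)\ .
\end{equation}
\end{theorem}

\subsection{BCS Theory as the Weak--Coupling Limit}\label{s:theorem}

In the next two statements, $\mathfrak{m}$, $G$ and $F$ refer to (\ref{e:H}) in the limit $L\to\infty$.

\begin{theorem}[Asymptotic exactness of BCS theory]\label{t:main}\mbox{}\newline
There are functions $T_c(U)$ and $k_F(U)$ satisfying
\[
\ln T_c=-\frac{1}{\rho U}+\mathcal{O}(|\ln U|)\ ,\qquad k_F=1+\mathcal{O}(U)\ ,
\]
with the following property. Set $T=\tau T_c$ and $h=\rho U\eta T_c$. Then, uniformly for $(\tau,\eta)$ in compact subsets of $(0,\infty)^2$,
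\[
\lim_{U\downarrow0}\frac{U\mathfrak{m}}{T_c}=\delta(\tau,\eta)\ .
\]
For $\varpi\in\pi\tau(2\mathbb{Z}+1)$, regard $T_cG(T_c\varpi,\bk)$ and $T_cF(T_c\varpi,\bk)$ as functions of $\xi=(|\bk|^2-k_F^2)/T_c$. They converge, in the weak$^*$ topology of $L^\infty(\mathbb{R})$, to
\[
\frac{i\varpi+\xi}{\varpi^2+\xi^2+\delta(\tau,\eta)^2}\qquad\text{and}\qquad\frac{\delta(\tau,\eta)}{\varpi^2+\xi^2+\delta(\tau,\eta)^2}\ .
\]
\end{theorem}

\begin{proof}
Take $k_F\doteq(1+\nu)^{-1/2}$. For each small $\lambda$, Equation (\ref{e:Tc}) defines a temperature $T_c^{\lambda}(U)$ which is independent of $T$ and $h$. It has the required logarithm, uniformly in $\lambda$. By Lemma \ref{l:gap}, the assertions hold for $T_c^\lambda$, up to errors whose upper limits as $U\to0$ tend to zero with $\lambda$. Now let $\lambda=\lambda(U)$ tend to zero sufficiently slowly, and undo the dilation. One choice of $\lambda(U)$ serves for an exhausting sequence of compact sets, all Matsubara indices and a countable dense set of test functions. This is enough, because $|G|,|F|\leq|\omega|^{-1}$.
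\end{proof}

\begin{corollary}[Critical temperature and universal gap ratio]\label{c:main}\mbox{}\newline
The order parameter $\delta_0(\tau)\doteq\lim_{\eta\downarrow0}\lim_{U\downarrow0}U\mathfrak{m}/T_c$ is positive if and only if $\tau<1$. It is then the gap in the limiting one--particle spectrum, it solves $\mathfrak{F}(\delta_0/\tau)=-\ln\tau$, and
\[
\lim_{\tau\downarrow0}2\delta_0(\tau)=2\pi\ee^{-\gamma_{\mathrm{E}}}\ .
\]
For $\tau>1$, the limiting pair susceptibility $\lim_{\eta\downarrow0}\delta(\tau,\eta)/\eta$ equals $1/\ln\tau$.
\end{corollary}

\begin{proof}
Let $\eta\downarrow0$ in (\ref{e:gap}) and use the properties of $\mathfrak{F}$.
\end{proof}

\section{Technical Proofs}\label{s:tech}

We use two published results on fermionic expansions.

The first is the bound of \cite[Section 2.4]{BP}, in its continuous--time limit. Consider the time--ordered thermal covariance of any self--adjoint one--particle Hamiltonian. A determinant of its matrix elements is bounded by the product of the norms of the vectors involved. This remains true after multiplying the entries by those of a positive matrix $\mathfrak{M}$ with unit diagonal.

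The second is the tree formula \cite{AR,SW}. The term of order $q$ in $\ln\mu_\Gamma\ast\ee^V$ is $1/q!$ times a sum over trees on $q$ copies of $V$. Each tree line contracts two legs with $\Gamma$. The other legs undergo the convolution $\mu_{\mathfrak{M}\otimes\Gamma}\ast$, where $\mathfrak{M}$ is a $q\times q$ matrix as above and is averaged with a probability measure.

\subsection{Proof of the A Priori Bounds}

\step{i} Up to a sign, a time--ordered expectation has the form
\[
Z^{-1}\,\mathrm{Tr}\big(\ee^{-t_1H}A_1\cdots\ee^{-t_nH}A_n\big)\ ,\qquad t_i\geq0\ ,\quad\textstyle\sum_it_i=\beta\ ,
\]
where $Z$ is the partition function. As in \cite{BP}, H\"older's inequality for Schatten norms bounds it by $\prod_i\|A_i\|$.

Next, equip the operators on the finitely many interacting modes with the scalar product $\langle A^*B+BA^*\rangle$. Commutation with $H$ is self--adjoint on this space. By the KMS condition, the two--point function of $(\psi_\up,\psi_\dn^*)$ is a matrix element of the free covariance of this one--particle Hamiltonian. The determinant bound now gives the Gaussian estimate, and the resolvent bound gives $|G|,|F|\leq|\omega|^{-1}$.

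\step{ii} Put $\mathfrak{a}\doteq(\bar\psi_\up,\psi_\dn)$ and $\mathfrak{b}\doteq(\bar\psi_\dn,\psi_\up)$. For a finite--rank operator $X$ on $L^2(\dd x;\mathbb{C}^2)$, let $Z(h,X)$ be the partition function with the additional weight $\exp(\mathfrak{a}^{t}X\mathfrak{b})$. We claim that
\begin{equation}\label{e:LY}
Z(h,X)\neq0\quad\text{if the Hermitian part of $h+X$ is strictly positive.}
\end{equation}

Convolve the fields in time with an even probability density whose Fourier transform has compact support. Only finitely many Grassmann variables then remain. Replace the integral of the quartic term by a Riemann sum. This term becomes
\[
\sum_ic_i\,(\mathfrak{a}_1\mathfrak{b}_1)(x_i)\,(\mathfrak{a}_2\mathfrak{b}_2)(x_i)\ ,\qquad c_i>0\ .
\]
The gauge invariant quadratic part of the exponent is $-\sum_\sigma\bar\psi_\sigma\mathcal{D}\psi_\sigma$ with a real operator $\mathcal{D}$. Add sources $u_i(\mathfrak{a}_1\mathfrak{b}_1)(x_i)$ and $v_i(\mathfrak{a}_2\mathfrak{b}_2)(x_i)$. The Gaussian integral is then proportional to
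\[
\det\Big[\begin{pmatrix}0&-\mathcal{D}\\ \mathcal{D}^{t}&0\end{pmatrix}+h+X+\sum_i(u_iE_i+v_iE_i')\Big]\ ,
\]
with positive rank--one matrices $E_i,E'_i$. The first matrix is anti--Hermitian. So the determinant has no zeros when all $u_i,v_i$ have real part larger than some negative number.

The interaction is restored by applying $\prod_i(1+c_i\partial_{u_i}\partial_{v_i})$ at $u=v=0$. By \cite[Section 2]{LS}, if two polynomials $A,B$ have no zeros when all variables have positive real part, then $A(\partial)B$ has none there or vanishes identically. We apply this, after a shift of the variables of $B$, with $A=1+c_iu_iv_i$. Since $A(\partial)$ is invertible on polynomials, the second alternative does not occur. This proves (\ref{e:LY}) for the approximation.

The approximations can be removed term by term in the power series of the weight, which is dominated by virtue of the determinant bound. Hurwitz's theorem gives (\ref{e:LY}), because $Z(h,0)>0$ for real $h$.

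Now take $X=\sum_{i=1}^mu_i\,\varphi_i\otimes\varphi_i'$ with unit vectors $\varphi_i,\varphi_i'$. Then $Z(h,X)/Z(h,0)$ is a polynomial of degree at most $m$ without zeros in the polydisc $|u_i|<\mathrm{Re}\,h/m$. Restricting it to complex lines shows that it is bounded by $2^m$ there. Cauchy's estimate bounds the moments with equally many $\mathfrak{a}$'s and $\mathfrak{b}$'s. The other moments vanish by spin conservation. Finally, the choice $X=u\,\bar\varphi\otimes\varphi$ with $\mathrm{Re}\,u\geq0$ shows that $\mathrm{Re}\langle\mathfrak{a}(\bar\varphi)\mathfrak{b}(\varphi)\rangle\geq0$. Hence $F\geq0$.

\step{iii} For $h\in[1,2]$, put the pairing term into the covariance. The one--particle Hamiltonian then has a gap, so the covariance decays rapidly, uniformly in $T\leq1$. For small $U$, the tree formula and the determinant bound give a uniformly convergent expansion. Its terms have Euclidean invariant limits as $L\to\infty$. By (ii) and Vitali's theorem, the moments converge on the whole half--plane, and the limits keep the invariance.

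The function $Z(h,0)$ is even, of exponential type, and has only imaginary zeros. Hadamard's factorization gives $\mathrm{Re}\,\mathfrak{m}\geq0$ for $\mathrm{Re}\,h>0$. So Vitali's theorem also applies to $\mathfrak{m}$.\hfill$\blacksquare$

\subsection{Single--Scale Integration and Change of Scale}\label{s:step}

We drop the index $j$, and mark quantities of scale $j+1$ with a prime. Since $l^2=\eps$, a sector lies in a box with sides $C\eps$, $C\eps$, $Cl$. On this box, rescaled to unit size, $p/\eps$ has bounded derivatives of all orders.

It follows that $g_sg_{\tilde s}\Gamma_j$ has weighted $L^1$--norm at most $C(\Lambda)/\eps$ in position space. Any covariance on the shell which is bounded by a fixed multiple of $|p|^{-1}$ has, between sectors, Gram vectors of norm $C(\eps l)^{1/2}$. By a \emph{normalized sector field} we mean $(\eps l)^{-1/2}$ times the field filtered by $g_s\chi(p/2\eps)$ and evaluated at a point. If $T\leq\eps$, its test function $\varphi$ satisfies
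\begin{equation}\label{e:packet}
\mathfrak{n}(\varphi)\leq C\ ,\qquad\|\varphi\|_2^2\leq C\eps\ ,
\end{equation}
also after a further filtering by $\chi_j$. These Gram constants and the constants in (\ref{e:packet}) do not depend on $\Lambda$ or $\eps_0$. We fix $\gamma\geq1$ much larger than all of them.

\begin{lemma}[Integration of one scale]\label{l:step}\mbox{}\newline
Let $\Gamma$ be a covariance on the shell which obeys the above Gram bound. Suppose that it connects each sector to boundedly many others, with weighted $L^1$--norm at most $B/\eps$. For $R\geq\gamma$, one has $\|\mu_\Gamma\ast V\|_{j,R}\leq\|V\|_{j,2R}$. The term of order $q\geq2$ in $\ln\mu_\Gamma\ast\ee^V$ has $\|\cdot\|_{j,R}$--norm at most $C^qB^{q-1}\|V\|^q_{j,3R}$. The constant terms per unit volume obey the same bounds, multiplied by $C\eps^2$. This holds for every $\alpha\in[0,8]$.
\end{lemma}

\begin{proof}
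Use the tree formula, fix the external sectors, and decompose each internal leg with $\{g_s\}$. Represent each vertex by an almost optimal kernel for its sector tuple. Gram's inequality gives a factor at most $\gamma(\eps l)^{1/2}$ for each internal leg outside the tree. The weight of the diameter is submultiplicative along the tree. Integrating the positions therefore gives the product of the vertex norms, with $B/\eps$ for each tree line. The normalization in Definition \ref{d:norm} turns $B/\eps$ into $B$.

If one external sector is prescribed, root the tree at its vertex and sum the sectors from the leaves. Each vertex gives $|\cdot|_1$. If three are prescribed, the paths joining these legs meet at one vertex, along three distinct legs. Take the supremum over these three sectors at that vertex, which gives $|\cdot|_3$. Every other vertex gives $|\cdot|_1$, with the fixed sector on the side of the prescribed leg for vertices on the paths. Thus exactly one vertex absorbs the factor $l^{-1}$. For constant terms there is an additional sum over the $2\pi/l$ sectors of a root leg.

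By Cauchy's estimate, the choice of $d$ tree legs at a vertex costs $d!\,R^{-d}$ and raises $2R$ to $3R$. The sum over trees of $\prod d!$ is at most $C^qq!$.
\end{proof}

Assign to each sector $s'$ of scale $j+1$ a \emph{parent} $s$ of scale $j$ with nearest center. For large $\Lambda$, the parent contains the box around $s'$ with a wide margin. Clearly $|V_n|^{(\alpha)}_{\mathbf{s}'}\leq|V_n|^{(\alpha)}_{\mathbf{s}}$. The \emph{spread} $\theta(\mathbf{s})$ of a tuple is $l$ plus the largest angle, modulo $\pi$, between two of its centers.

\begin{lemma}[Four momenta near a circle]\label{l:four}\mbox{}\newline
The norm $\|V_4\|_j$ is comparable to $\sup_{\mathbf{s}}|V_4|_{\mathbf{s}}$. On a tuple of spread $\theta\geq Cl$, one channel has transfer $\mathcal{O}(\eps/\theta)$, and the other two have spatial transfer at least $c\theta$.
\end{lemma}

\begin{proof}
Let $\bk_1+\cdots+\bk_4=0$ be the incoming momenta, and $\bq_m\doteq\bk_1+\bk_m$. Then
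\[
2\bq_2\cdot\bq_3=|\bk_1|^2+|\bk_4|^2-|\bk_2|^2-|\bk_3|^2=\mathcal{O}(\eps)\ ,
\]
and likewise for the other pairs. The Gram matrix of three vectors in the plane is singular. So one of them, say $\bq_2$, is $\mathcal{O}(l)$. Consequently, one sector can be completed to a compatible tuple in $\mathcal{O}(1/l)$ ways, and three sectors in $\mathcal{O}(1)$ ways. This proves the first assertion.

If $\theta\geq Cl$, then $\bk_1$ makes an angle at least $c\theta$, modulo $\pi$, with $\bk_3$ and with $\bk_4$. Thus $|\bq_3|,|\bq_4|\geq c\theta$ on the whole tuple. These two vectors are nearly orthogonal, and their scalar products with $\bq_2$ are $\mathcal{O}(\eps)$.
\end{proof}

\begin{lemma}[Change of scale]\label{l:scale}\mbox{}\newline
With constants independent of $\Lambda$ and $\eps_0$:\newline
\emph{(i)} For $n\geq6$, $\|V_n\|_{j+1}\leq(C^n\Lambda^{-n/16}+Cl_0\mathbf{1}[n=6])\|V_n\|_j$.\newline
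\emph{(ii)} $|V_4|_{\mathbf{s}'}\leq C|V_4|^{(0)}_{\mathbf{s}}+C\Lambda^{-8}|V_4|_{\mathbf{s}}$.\newline
\emph{(iii)} $\|V_2\|_{j+1}\leq C\Lambda\|V_2\|_j$. If $V_2$ is rotation invariant and vanishes at $p=0$ to order $b\in\{1,2\}$, the factor improves to $C\Lambda^{1-b}$.
\end{lemma}

\begin{proof}
(i) A sector has $\mathcal{O}(\Lambda^{1/2})$ children, and momentum conservation leaves $\mathcal{O}(n)$ choices for the last child. So $|V_n|_3$ grows by at most $C^n\Lambda^{(n-4)/2}$, and $|V_n|_1$ by at most $C^n\Lambda^{(n-2)/2}$. Including the normalization, the factors are $C^n\Lambda^{1-n/4}$ and $C^n\Lambda^{3/2-n/4}$. Only $|V_6|_1$ needs a better estimate.

Fix the first child. There are $\mathcal{O}(1)$ parent tuples of spread at most $Cl$, and each is bounded by $|V_6|_3$. They give the term $Cl_0$.

Let the spread be $\theta\geq Cl$. The first momentum is a signed sum of the other five. Hence two of these five make an angle at least $c\theta$ modulo $\pi$. Choose the children of the remaining three freely. Consider two conserving configurations that share these four children. The sums of the corresponding four momenta differ by $\mathcal{O}(l')$. In the direction normal to any of the six sectors, they differ by only $\mathcal{O}(\theta l'+\eps')=\mathcal{O}(\theta l')$. Up to $\mathcal{O}(\eps')$, this difference is compensated by displacements of the last two momenta along two chords whose angle is at least $c\theta$. Both displacements are therefore $\mathcal{O}(l')$. So there are $\mathcal{O}(\Lambda^{3/2})$ tuples of children instead of $\mathcal{O}(\Lambda^2)$, as required.

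(ii) Take a Schwartz function $\varsigma=1+\mathcal{O}(|x|^8)$ of the position variables, radial and with Fourier transform supported in the unit ball. Split a kernel as
\[
K=K\varsigma(\eps'\cdot)+K\big(1-\varsigma(\eps'\cdot)\big)\ .
\]
Near $\mathbf{s}'$, the Fourier transform of the first part is a local average of $V_4$, so it does not depend on the choice of $K$. For this part use a kernel which is almost optimal for $\alpha=0$. For the second part use one which is almost optimal for $\alpha=8$.

(iii) The first bound is immediate. For the second, use the same splitting and put $X\doteq|V_2|_1$. The second part has norm $\mathcal{O}(\Lambda^{-8}X)$ at the new scale, which also bounds its value and $\eps'$ times its gradient. The first part is a function of $p$ alone. Its derivatives of order $m\geq b$ are $\mathcal{O}(X\eps^{-b}\eps'^{\,b-m})$. By Taylor's formula, it is $\mathcal{O}(\Lambda^{-b}X)$, together with all its derivatives, on the rescaled box around $s'$. Multiplying by a cutoff adapted to this box gives a kernel of that size.
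\end{proof}

In particular, for large $\Lambda$, restriction to the next scale satisfies
\begin{equation}\label{e:restrict}
\|V\|_{j+1,12\gamma}\leq C\Lambda\,\|V\|_{j,\gamma}\ .
\end{equation}

\subsection{Proof of the Flow Estimates}

We prove Theorem \ref{t:flow}. The constants are chosen in the order $\Lambda,\eps_0,c_*,\lambda_*$.

\step{i} \emph{The recursion.} The covariance $\mathcal{C}-\mathcal{C}_0$ decays rapidly. It has a determinant bound by \cite{BP} and Gram's inequality. The proof of Lemma \ref{l:step}, without sectors, gives $\cV_0$ for $|h|\leq r_0$ if $c_*$ is small. At $h=0$,
\[
\cV_0=U\!\int\bar\psi_\up\bar\psi_\dn\psi_\dn\psi_\up+(\nu+\mathcal{O}(U))\sum_\sigma\int\bar\psi_\sigma\psi_\sigma+\mathcal{O}(U^2)\ ,
\]
where the term $\mathcal{O}(U)$ is a number. Also $y_0=1+\mathcal{O}(U)$ and $\|\cV_0-\cV_0^0\|_0=\mathcal{O}(U)$.

The subsequent steps have the form
\begin{equation}\label{e:rec}
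\cV_{j+1}=\mu_{\mathcal{C}_{j+1}}\ast\ln\mu_{\Gamma_j}\ast\exp(\mu_{-\mathcal{C}_j}\ast\cV_j)=\cV_j+\mathcal{N}_j(\cV_j)\ ,
\end{equation}
with the constant term added to $P_j$. By Lemma \ref{l:step} and (\ref{e:restrict}), the maps $\mathcal{N}_j$ are analytic on a ball, uniformly in $j$, and start at second order. Their second--order term consists of two vertices joined by $m\geq1$ lines, which carry $\mathcal{C}_j^{\otimes m}-\mathcal{C}_{j+1}^{\otimes m}$. By Lemma \ref{l:scale}, we can choose $\Lambda$ and $\eps_0$ so that
\begin{equation}\label{e:contract}
\|\cR^{(m)}_j\|_{j+1}\leq\tfrac14\|\cR^{(m)}_j\|_j\ ,\qquad m\geq0\ ,
\end{equation}
provided that $r_{j+1}\leq2r_j/\Lambda$ when $m\geq1$.

In (ii)--(iv) we set $h=0$. We assume inductively, up to scale $j$, that (\ref{e:lambda}) holds and that
\begin{equation}\label{e:ind}
|\nu_i|\leq\lambda_i\eps_i\ ,\qquad w_i\doteq\sup_{\mathbf{s}}|Q_i|_{\mathbf{s}}\leq A\lambda_i\ ,\qquad|z_i|\leq A'\lambda_i\ .
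\end{equation}
In these three steps, $\mathcal{O}(\cdot)$ may depend on $A,A'$, but $C$ may not. We choose $\lambda_*$ after $A$ and $A'$. From (\ref{e:lambda}),
\begin{equation}\label{e:sums}
\lambda_i\leq2\lambda_j\ \ (i\leq j)\ ,\qquad\sum_{i<j}\lambda_i^2\leq C\lambda_j\ ,\qquad\sum_{i<j}(\lambda_i^3+\lambda_i^2\Lambda^{-i/8})\leq C\lambda_j^2\ .
\end{equation}
By (\ref{e:contract}), $\cR_j^{(0)}$ and $\mathcal{N}_j(\cV_j)$ have norm $\mathcal{O}(\lambda_j^2)$. The increment $Q_{i+1}-Q_i$ thus has momentum derivatives $\mathcal{O}(\lambda_i^2/\eps_i)$. Summation over $i$ proves (\ref{e:offshell}) in every channel.

\step{ii} \emph{Amplitudes on the Fermi circle.} The quartic increment is
\begin{equation}\label{e:Qinc}
Q_{i+1}-Q_i=B_i+B_i'+\mathcal{O}(\lambda_i^3)\ .
\end{equation}
Here $B_i$ is the sum over the channels of the bubbles formed by two vertices $Q_i$. The term $B'_i=\mathcal{O}(\lambda_i^2)$ has a quadratic vertex and a line $\Gamma_i$ on an external leg. It vanishes on the shell of scale $i+2$, so these terms do not accumulate.

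One line of a bubble is $\Gamma_i$. Estimate it in $L^1$ and the other line in $L^\infty$. For the channel $(12)(34)$ this gives
\begin{equation}\label{e:bubble}
|B_i|^{(\alpha)}_{\mathbf{s}}\leq Cl_i\sum|Q_i|^{(\alpha)}_{s_1,s_2,s,\tilde s}\,|Q_i|^{(\alpha)}_{s^*,\tilde s^*,s_3,s_4}\ .
\end{equation}
Once the loop sector $s$ is chosen, there are at most $C$ choices for $\tilde s,s^*,\tilde s^*$. If the spatial transfer is at least $\theta\geq Cl_i$, then the cosine of its angle with the loop momentum is determined up to $Cl_i/\theta$. This restricts $s$, and the contribution of that channel is at most
\begin{equation}\label{e:crossed}
Cw_i^2(l_i/\theta)^{1/2}\ .
\end{equation}

Consider $v_i(\phi)\doteq Q_i(0,0,\phi)$ in a given channel. The other two channels have transfer at least $c|\sin\phi|$. By (\ref{e:crossed}), they contribute $\mathcal{O}(\lambda_i^2l_i^{1/4})$ to $v_{i+1}-v_i$ in $L^2(\dd\phi)$. In the given channel, (\ref{e:offshell}) allows us to replace both vertices by $v_i$, with an error $\mathcal{O}(\lambda_i^3)$. What remains is the angular convolution of $v_i$ with itself, multiplied by
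\[
\rho\int\frac{\dd\omega\,\dd e}{2\pi}\,\frac{\chi_i^2-\chi_{i+1}^2}{|D|^2}=\rho\ln\Lambda\qquad\text{or}\qquad\rho\int\frac{\dd\omega\,\dd e}{2\pi}\,\frac{\chi_i^2-\chi_{i+1}^2}{D^2}=0\ .
\]
The first case is the Cooper channel, and the second covers the particle--hole channels.

Convolution is diagonal in the angular harmonics, and the constant Cooper harmonic is a spin singlet. This proves (\ref{e:lambda}) at the next scale. The other Cooper harmonics have an $L^2$--norm $b_i$ which satisfies $b_0=\mathcal{O}(U^2)$ and
\[
b_{i+1}\leq b_i+Cb_i^2+\mathcal{O}(\lambda_i^3+\lambda_i^2\Lambda^{-i/8})\ .
\]
So $b_j=\mathcal{O}(\lambda_j^2)$, by (\ref{e:sums}). The particle--hole amplitudes change by $\mathcal{O}(\lambda_j^2)$ in total. With (\ref{e:offshell}), we obtain in every channel
\begin{equation}\label{e:L2}
\sup_{p,p'}\|Q_j(p,p',\cdot)\|_{L^2(\dd\phi)}\leq C\lambda_j\ .
\end{equation}

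\step{iii} \emph{From amplitudes to sector norms.} We now recover the bound on $w_j$ from (\ref{e:L2}). We claim that
\begin{equation}\label{e:key}
|Q_j|^{(0)}_{\mathbf{s}}\leq C\lambda_j+\mathcal{O}(\lambda_j^2)\ln(4/\theta)\ ,\qquad\theta=\theta(\mathbf{s})\ .
\end{equation}
By (\ref{e:Qinc}), it suffices to estimate $\sum_{i<j}|B_i|^{(0)}_{\mathbf{s}}$. Each summand is $\mathcal{O}(\lambda_j^2)$, so we may disregard $C\ln(4/\theta)$ values of $i$. This settles the case $\theta\leq Cl_j$. Otherwise apply Lemma \ref{l:four}. In the two channels with transfer at least $c\theta$, (\ref{e:crossed}) sums to $\mathcal{O}(\lambda_j^2)$ over the scales with $l_i\leq c\theta$.

In the third channel, use as variables one momentum $k,k'$ from each pair and the transfer $q$. They lie in a product of two sector boxes and a ball of radius $\kappa\doteq C\eps_j/\theta$. We may assume that $\eps_i\geq\kappa$. On this nine--dimensional domain, rescaled to unit size, a $C^5$ function is the Fourier transform of a measure whose mass is bounded by its $C^5$--norm, up to a constant.

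Let $\hat k\doteq(0,\bk/|\bk|)$. The functions $\hat k-k$, $\hat k'-k'$ and $q$ are at most $C\kappa$, and so are their rescaled derivatives. Represent $B_i$ by a kernel $K(x,x',x'')$ of scale $i$. The difference $B_i(k,k',q)-B_i(\hat k,\hat k',0)$ is obtained by inserting in its Fourier integral the factor
\[
1-\exp i\big((\hat k-k)x+(\hat k'-k')x'-qx''\big)\ .
\]
The $C^5$--norm of this factor is at most $C(\kappa/\eps_i)(1+\eps_i|(x,x',x'')|)^5$. Hence the difference has $|\cdot|^{(0)}_{\mathbf{s}}$--norm $\mathcal{O}(\lambda_i^2\kappa/\eps_i)$. The sum of these errors is $\mathcal{O}(\lambda_j^2)$.

The function $B_i(\hat k,\hat k',0)$ is an integral, with bounded total weight, of convolutions $(u\ast\tilde u)(\phi-\phi')$. Here $\phi,\phi'$ are the angles of $\bk,\bk'$, and $u,\tilde u$ are of the form $Q_i(0,p,\cdot)$, $Q_i(p,0,\cdot)$. On a rescaled sector box, $\phi$ differs from an affine function of $\bk$ by at most $C\eps_j$ in $C^2$. So $\ee^{im(\phi-\phi')}$ has norm at most $C(1+\eps_j|m|)^4$. By Parseval's identity, (\ref{e:L2}) and $|u''|,|\tilde u''|\leq Cw_i\eps_i^{-2}$, the convolution has norm at most
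\[
C\sum_m|u_m||\tilde u_m|(1+\eps_j|m|)^4\leq C\lambda_i^2+\mathcal{O}(\lambda_i^2)(\eps_j/\eps_i)^4\ ,
\]
where $u_m,\tilde u_m$ are the Fourier coefficients. Now (\ref{e:sums}) proves (\ref{e:key}).

Insert (\ref{e:key}) into (\ref{e:bubble}). The spread at each vertex is at least the angle, modulo $\pi$, between a loop sector and a fixed external one. The logarithm is square integrable in this angle. Hence $|B_i|^{(0)}_{\mathbf{s}}\leq C\lambda_i^2$ for \emph{all} tuples, and (\ref{e:Qinc}) gives $\sup_{\mathbf{s}}|Q_j|^{(0)}_{\mathbf{s}}\leq C\lambda_j$. By Lemma \ref{l:scale} (ii),
\[
w_{j+1}\leq C\lambda_j+\tfrac14w_j+\mathcal{O}(\lambda_j^2)\ .
\]
This reproduces $w_{j+1}\leq A\lambda_{j+1}$ if $A$ is large.

\step{iv} \emph{Quadratic terms.} Three terms of order $\lambda_j^2$ could contribute to $z_{j+1}-z_j$. The one with two quadratic vertices vanishes near $p=0$. The one with a quadratic and a quartic vertex contributes $\mathcal{O}(\lambda_j^3)$, by (\ref{e:offshell}). The one with two quartic vertices is at most $Cw_j^2$. Thus $|z_{j+1}|\leq CA^2\lambda_{j+1}$, and this fixes $A'$.

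It remains to arrange the first condition in (\ref{e:ind}). The numbers $\hat\nu_j\doteq\nu_j/\eps_j$ satisfy
\[
\hat\nu_0=(\nu+\mathcal{O}(U))/\eps_0\ ,\qquad\hat\nu_{j+1}=\Lambda\hat\nu_j+\mathcal{O}(\lambda_j^2)\ ,
\]
and the flow depends continuously on $\nu\in[-CU,CU]$. Consider the two sets of $\nu$ for which $\hat\nu_j$ first leaves $[-\lambda_j,\lambda_j]$ upwards, respectively downwards, before $\lambda_j$ reaches $\lambda_*$. They are disjoint, and each contains an endpoint of the interval. They are open, because a trajectory which touches the boundary leaves on the same side at the next step. So some $\nu$ belongs to neither set. We fix this $\nu$.

\step{v} \emph{The pairing field.} The term with coefficient $y_j$ has norm at most $Cc_*$. For small $c_*$, (\ref{e:rec}) and (\ref{e:contract}) give by induction $\|\cV_j\|_j\leq Cc_*$. Every term of $\mathcal{N}_j$ linear in $h$ contains a vertex independent of $h$, so $\|\cR_j^{(1)}\|_j=\mathcal{O}(\lambda_j)$. At $p=0$, the only term of order $y_j\lambda_j$ is the Cooper bubble. Therefore
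\[
y_{j+1}=y_j\big(1+\lambda_j\ln\Lambda+\mathcal{O}(\lambda_j^2)\big)\ .
\]
In particular $r_{j+1}\leq2r_j/\Lambda$. Comparison with (\ref{e:lambda}) gives the first part of (\ref{e:y}).

The second part of (\ref{e:y}) is known in degrees $0$ and $1$. Let $d_j$ be the norm of the difference in degrees at least $2$. On the relevant ball, $\mathcal{N}_j$ has Lipschitz constant $Cc_*$. Replacing $y_j$ by $y_{j+1}$ in $\cV^0_{j+1}$ costs $\mathcal{O}(\lambda_j)$, by Cauchy's estimate on the disc of the previous scale. So $d_{j+1}\leq\frac12d_j+\mathcal{O}(\lambda_j)$, and $d_j=\mathcal{O}(\lambda_j)$.

Finally, $P_{i+1}-P_i$ is even in $h$ and is $\mathcal{O}(\eps_i^2)$ for $|h|\leq r_i$. Its coefficient of $h^2$ is $\rho y_i^2(\ln\Lambda+\mathcal{O}(\lambda_i))$. By (\ref{e:lambda}), $\sum_{i<j}\lambda_i^2\ln\Lambda=\lambda_j+\mathcal{O}(U+\lambda_j^2)$. With (\ref{e:y}), this gives the main term of (\ref{e:P}). The first integration and the higher powers of $h$ contribute at most $C|h|+C\sum_{i<j}\eps_i^2|h|^3r_i^{-4}=\mathcal{O}(y_j^2|h|)$.\hfill$\blacksquare$

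\subsection{Positive Temperature and Finite Volume}

Let $J$ be a scale covered by Theorem \ref{t:flow}. Definition \ref{d:norm} and Lemma \ref{l:step} make sense at $T>0$ and $L<\infty$, with the periodic distance. Restricting a symbol to discrete momenta periodizes its kernels and does not increase its norm.

\begin{lemma}[Dependence on temperature and volume]\label{l:volume}\mbox{}\newline
For $T\leq c\eps_J$ and $L=\infty$, the integrations up to scale $J$ converge, and their results satisfy
\[
\|\cV_J^T-\cV_J\|_J+\eps_J^{-2}\sup_{|h|\leq r_J}|P_J^T-P_J|\leq C(T/\eps_J)^{1/2}\qquad(\alpha=4)\ .
\]
They also converge for large finite $L$. The results differ from those at $L=\infty$ by terms which, for $\alpha=0$, vanish as $L\to\infty$.
\end{lemma}

\begin{proof}
Work with the functionals $V_j$, so that only the rapidly decaying covariances $\Gamma_j$ occur. Compare two procedures: integrating and then periodizing, or periodizing and then integrating. After unfolding the tree lines, their expansions differ only in the entries of the determinants. An entry at separation $x$ changes by at most
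\[
C\eps_jl_j\,(T/\eps_j)^3(1+\eps_j|x|)^3\ .
\]
For $|t|\leq\beta/2$ this follows from decay, and otherwise it is trivial. Interpolate linearly between the two covariances. This preserves the Gram bound, and the derivative of a determinant with $n$ legs has at most $n^2$ terms. The margin in $\gamma$ absorbs this factor. Hence the two procedures differ by $\mathcal{O}((T/\eps_j)^3)$ in the norm with $\alpha=5$. The first integration is treated in the same way.

By Lemma \ref{l:step} and (\ref{e:restrict}), each step amplifies a small error by at most $\Lambda^2$. The total error is at most $C\sum_{j<J}(T/\eps_j)^3\Lambda^{2(J-j)}=\mathcal{O}((T/\eps_J)^3)$. In particular, the flow stays within the domain of convergence. The constant terms are summed likewise.

Before the last restriction, pass to Wick--ordered symbols. The entries of $\mathcal{C}_J$ at temperature $T$ are Riemann sums of a function with singularity $|p|^{-1}$. They differ from those at $T=0$ by at most $C\eps_Jl_J(T/\eps_J)^{1/2}(1+\eps_J|x|)$. The same interpolation gives the stated bound. For finite $L$, repeat the argument with spatial periodization at fixed $T$ and $J$.
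\end{proof}

\subsection{Factorization Below the Last Scale}

Fix a small $\lambda<\lambda_*/2$. Let $J$ be the first scale with $\lambda_J\geq\lambda$, and $M\doteq\eps_J$. Summing the increments of $1/\lambda_j$ in (\ref{e:lambda}) gives
\begin{equation}\label{e:M}
\ln\frac1M=\frac1{\rho U}-\frac1{\lambda_J}+\mathcal{O}(|\ln U|)\ .
\end{equation}

The \emph{low field} $\psi_<$ has covariance $\mathcal{C}_J$ and weight (\ref{e:eff}). Under the free measure, $\psi_<-\chi_J\psi$ is independent of the full field $\psi$, and the interaction depends only on $\psi$. Hence, in the interacting theory,
\begin{equation}\label{e:low}
\psi_<=\chi_J\psi+\psi'\ ,
\end{equation}
where $\psi'$ is an independent Gaussian field with covariance $\chi_J(1-\chi_J)/D$. By Proposition \ref{p:apriori} (i) and (\ref{e:packet}), for real $h$ the moments of $n$ normalized sector fields of $\psi_<$ are at most $\gamma^n$. The same holds for their Gaussian counterparts. Together with Lemma \ref{l:volume}, this allows us to take $L\to\infty$ in all the identities below.

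\begin{lemma}[Asymptotic Gaussianity of the low field]\label{l:gauss}\mbox{}\newline
Let $T\leq\lambda^8M$, and let $h/(UM)$ stay in a compact subset of $(0,\infty)$. For each $n\geq4$, the truncated expectations of $n$ normalized sector fields of $\psi_<$ tend to zero as $U\to0$, uniformly in their sectors and positions.
\end{lemma}

\begin{proof}
First take $h\in[r_J/2,r_J]$. Absorb the quadratic functional $\cV_J^0(y_Jh)$ into the Gaussian measure. By (\ref{e:low}) for the free theory, the new covariance is
\[
\Gamma=\chi_J^2\,\mathcal{C}_{\mathrm{BCS}}+\chi_J(1-\chi_J)/D\ ,
\]
where $\mathcal{C}_{\mathrm{BCS}}$ is the free covariance with pairing field $y_Jh\in[c_*M/2,c_*M]$. It is bounded by $C/|p|$ and is smooth on the scale $M$. So it satisfies the hypotheses of Lemma \ref{l:step}, with a fixed $B$. By (\ref{e:y}) and Lemma \ref{l:volume}, the remaining interaction has norm $\mathcal{O}(\lambda)$. Its integration therefore converges and gives a functional $\mathcal{W}$ of bounded norm.

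The truncated expectation of order $n$ is $n!\,\mathcal{W}_n$ applied to the functions $\Gamma\varphi_i$, up to a sign. Each of these lives in boundedly many sectors. Its supremum is $\mathcal{O}((Ml_J)^{1/2})$, and its $L^1$--norm is $\mathcal{O}((Ml_J)^{-1/2}M^{-1})$. So the expectation is at most
\begin{equation}\label{e:small}
C_n(Ml_J)^{n/2-1}M^{-1}|\mathcal{W}_n|_3\leq C_n'\,l_J\ .
\end{equation}

Now regard it as a function of $u\doteq h/(UM)$. By (\ref{e:low}), (\ref{e:packet}) and Proposition \ref{p:apriori}, it is analytic for $\mathrm{Re}\,u>0$, and bounded there by $C_n(U\,\mathrm{Re}\,u)^{-n/2}$. By (\ref{e:y}), the bound (\ref{e:small}) holds on an interval of values of $u$ which depends on $\lambda$ but not on $U$. The two--constants theorem bounds the function, on any compact subset of the half--plane, by a constant times $U^{-n/2}l_J^{\,b}$. The constant and the exponent $b>0$ are independent of $U$. By (\ref{e:M}), $l_J$ is exponentially small in $1/U$, so this bound tends to zero.
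\end{proof}

\subsection{Derivation of the Gap Equation}

Write $\int_p\doteq T\sum_\omega\int\dd e$. From $T\sum_\omega(\omega^2+E^2)^{-1}=\tanh(E/2T)/(2E)$ one obtains, for $T,\Delta\leq1$,
\begin{equation}\label{e:Pi}
\int_p\frac{\chi(p)^2}{|p|^2+\Delta^2}=\ln\frac1T+c_\chi-\mathfrak{F}(\Delta/T)+\mathcal{O}(T+\Delta^2)\ ,
\end{equation}
where $c_\chi$ depends only on $\chi$. Set $\zeta_i\doteq1-z_{J,i}=1+\mathcal{O}(\lambda)$ and
\begin{equation}\label{e:Tc}
T_c^\lambda\doteq M\exp\big(c_\chi-\zeta_1\zeta_2/\lambda_J\big)\ .
\end{equation}
By (\ref{e:M}), $\ln T_c^\lambda=-1/(\rho U)+\mathcal{O}(|\ln U|)$.

\begin{lemma}[Gap equation]\label{l:gap}\mbox{}\newline
Let $T=\tau T_c^\lambda$ and $h=\rho U\eta T_c^\lambda$, with $(\tau,\eta)$ in a compact subset of $(0,\infty)^2$. Then, uniformly on this set,
\[
\lim_{\lambda\downarrow0}\limsup_{U\downarrow0}\big|U\mathfrak{m}/T_c^\lambda-\delta(\tau,\eta)\big|=0\ .
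\]
There is a shift $e_0=\mathcal{O}(\lambda M)$, independent of $\tau$ and $\eta$, such that the assertions of Theorem \ref{t:main} on $G$ and $F$ hold in the same sense, with $\xi=(e-e_0)/T_c^\lambda$.
\end{lemma}

\noindent In Theorem \ref{t:main}, this exponentially small shift is absorbed into $k_F$, by replacing $k_F^2$ with $(1+e_0)/(1+\nu)$.

\begin{proof}
Measure energies in units of $M$. Then $T$ and $\Delta_h\doteq y_Jh$ are $\mathcal{O}(\ee^{-c/\lambda})$. At fixed $\lambda$ they are bounded away from zero. Terms of relative size $\ee^{-c/\lambda}$ are absorbed below into the stated errors. These include the corrections from Lemma \ref{l:volume} and the higher powers of $h$. It is enough to consider sequences $U\to0$ along which $\tau$, $\eta$, $\lambda_J$, $z_J$ and $\Delta_h$ converge. We may pass to subsequences.

\step{i} \emph{The closed equation.} Let $\mathbb{G}_U$ be the matrix two--point function of $\psi_<$, and $\Sigma_U$ the quadratic symbol of
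\begin{equation}\label{e:Sigma}
\mu_{\mathbb{G}_U}\ast V_J^T=\mu_{\mathbb{G}_U-\mathcal{C}_J}\ast\cV_J^T\ .
\end{equation}
Both are functions of $p$ alone. By the Gaussian moment bound, $\Sigma_U$ has weighted norm $\mathcal{O}(\lambda)$. Its kernel extends it to real $\omega$, with $C^2$--norm $\mathcal{O}(\lambda)$. Along a subsequence, $\Sigma_U\to\Sigma$ in $C^1$, and $\mathbb{G}_U\to\mathbb{G}$ weakly$^*$ in $L^\infty$.

Gaussian integration by parts expresses $D\langle\psi_<\bar\psi_<\rangle-\chi$ as $\chi$ times the correlation of a derivative of $V_J^T$ with one field. The other components are analogous. Test this identity in one sector against a smooth function of $p$. By the moment bound and the $|\cdot|_1$--part of the norm, the terms of degree above $n$ contribute $\mathcal{O}(2^{-n})$. This holds for the true and for the Gaussian expectation. In bounded degree, Lemma \ref{l:gauss} replaces the former by the latter.

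The limit is Dyson's equation with self--energy $\Sigma$. Let $\Sigma^{\mathrm{n}}$ and $W$ be the normal and anomalous parts of $\Sigma$. By the symmetries, $W$ is real and $\Sigma^{\mathrm{n}}(-\omega,e)=\overline{\Sigma^{\mathrm{n}}(\omega,e)}$. The components of $\mathbb{G}$ are therefore, almost everywhere,
\begin{equation}\label{e:Dyson}
G_<=\frac{\chi\,\overline{\mathsf{D}}}{|\mathsf{D}|^2+\chi^2W^2}\ ,\qquad F_<=\frac{\chi^2W}{|\mathsf{D}|^2+\chi^2W^2}\ ,\qquad\mathsf{D}\doteq D-\chi\Sigma^{\mathrm{n}}\ .
\end{equation}

\step{ii} \emph{A first estimate.} Since $\mathsf{D}-D=\mathcal{O}(\lambda)$ in $C^1$, the function $\mathsf{D}$ has a zero $p_*=(0,e_*)$ with $e_*=\mathcal{O}(\lambda)$, and $|\mathsf{D}|$ is comparable to $|p-p_*|$. For $|p|\geq C\lambda$, (\ref{e:Dyson}) gives $|\mathbb{G}-\mathcal{C}_J|\leq C\lambda|p|^{-2}$. For smaller $|p|$, use $|\mathbb{G}|\leq C|p-p_*|^{-1}$. Thus
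\begin{equation}\label{e:theta}
\int_p|\mathbb{G}-\mathcal{C}_J|=\mathcal{O}(\vartheta)\ ,\qquad\vartheta\doteq\lambda|\ln\lambda|\ .
\end{equation}

In computing the limit of (\ref{e:Sigma}), we may replace $\mathbb{G}_U$ by $\mathbb{G}$. Indeed, weak$^*$ convergence makes the normalized sector two--point functions of $\mathbb{G}_U-\mathbb{G}$ vanish uniformly at bounded separations. Large separations are controlled by the weights, and large degrees by the moment bounds. By (\ref{e:theta}) and Gram's inequality, each contraction on the right side of (\ref{e:Sigma}) then gives a factor $\mathcal{O}(\vartheta)$.

\step{iii} \emph{The self--energy.} From (\ref{e:sizes}),
\begin{equation}\label{e:gradD}
\nabla\mathsf{D}(p)=(-i\zeta_1,\zeta_2)+\mathcal{O}(\lambda\vartheta+\lambda|p|)\ .
\end{equation}
By Proposition \ref{p:apriori} (ii) and (\ref{e:low}), $F_<\geq0$. Put
\[
\Phi\doteq\int_pF_<=\int_p|F_<|\ ,\qquad\Delta\doteq\Delta_h+\lambda_J\Phi>0\ .
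\]
By gauge invariance, $W$ is odd under a joint change of sign of $h$ and $F_<$. So each of its terms contains a factor $\Delta_h$ or an anomalous contraction. By Cauchy's estimate in a parameter multiplying $F_<$, that contraction can be counted as $\mathcal{O}(\Phi)$ instead of $\mathcal{O}(\vartheta)$. By (\ref{e:sizes}) and (\ref{e:offshell}), the contributions to $W(p)$ are the following.
\begin{itemize}
\item The terms linear in $h$ give $\Delta_h(1+\mathcal{O}(\lambda|p|+\lambda\vartheta))$.
\item The vertex $Q_J$ gives $\lambda_J\Phi+\mathcal{O}(\lambda^2)\int_{p'}(|p|+|p'|)F_<(p')$.
\item The remainder $\cR_J^{(0)}$ gives $\mathcal{O}(\lambda^2\vartheta\Phi)$.
\end{itemize}
In particular $W=\mathcal{O}(\Delta)$. By (\ref{e:Dyson}), $\int_p|p|F_<\leq C\Delta+|e_*|\Phi=\mathcal{O}(\Delta)$. Hence
\begin{equation}\label{e:W}
W(p)=\Delta\big(1+\mathcal{O}(\lambda\vartheta+\lambda|p|)\big)\ .
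\end{equation}

\step{iv} \emph{The gap.} Insert (\ref{e:gradD}) and (\ref{e:W}) into (\ref{e:Dyson}). Since $\Delta=\mathcal{O}(\lambda)$,
\[
F_<=\frac{\chi^2\Delta\,\big(1+\mathcal{O}(\lambda\vartheta+\lambda|p|)\big)}{\zeta_1^2\omega^2+\zeta_2^2(e-e_*)^2+\Delta^2}\ .
\]
Integrate this, using (\ref{e:Pi}) and $\ln(1/T)=\mathcal{O}(1/\lambda)$. With (\ref{e:Tc}), we get
\[
\frac{\Phi}{\Delta}=\frac1{\lambda_J}-\frac{\ln\tau+\mathfrak{F}(\Delta/T)}{\zeta_1\zeta_2}+\mathcal{O}(\vartheta)\ .
\]
On the other hand, $\Phi=(\Delta-\Delta_h)/\lambda_J$ by definition. By (\ref{e:y}), $\Delta_h/\lambda_J=\eta T_c^\lambda(1+\mathcal{O}(\lambda))$. So the positive number $\delta\doteq\Delta/T_c^\lambda$ satisfies
\[
\delta\big(\ln\tau+\mathfrak{F}(\delta/\tau)+\mathcal{O}(\vartheta)\big)=\eta\big(1+\mathcal{O}(\lambda)\big)\ .
\]
Since $\mathfrak{F}$ is increasing and unbounded, $\delta\to\delta(\tau,\eta)$ as $\lambda\to0$, uniformly on the compact set.

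\step{v} \emph{The pair amplitude.} By (\ref{e:eff}), $2\mathfrak{m}$ is $\partial_hP_J^T$ plus the expectation of $\partial_hV_J^T$ per unit volume. Divide by $y_J$ and evaluate this expectation as in (i)--(iii). The term with coefficient $y_J$ gives $2\rho\Phi$. The other terms give $\mathcal{O}(\lambda\Phi+\Delta_h)=\mathcal{O}(\Delta)$. With (\ref{e:P}),
\[
\lim\frac{\mathfrak{m}}{\rho y_J}=\frac{\Delta_h}{\lambda_J}+\Phi+\mathcal{O}(\Delta)=\frac{\Delta}{\lambda_J}\big(1+\mathcal{O}(\lambda)\big)\ .
\]
By (\ref{e:y}), $\lim U\mathfrak{m}=\Delta(1+\mathcal{O}(\lambda))$. This proves the first assertion.

\step{vi} \emph{The two--point functions.} Where $\chi=1$, the low field is the physical field. So (\ref{e:Dyson}), (\ref{e:gradD}) and (\ref{e:W}) give the asserted limits with $\xi=(e-e_*)/T_c^\lambda$. It remains to show that $e_*$ is independent of $(\tau,\eta)$ up to $o(T_c^\lambda)$.

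Compare two values of $(\tau,\eta)$ along the same sequence, using the left side of (\ref{e:Sigma}). By the proof of Lemma \ref{l:volume}, $V_J^T$ differs from $V_J$ by $\mathcal{O}(T^3)$. By gauge invariance, $h$ and $F_<$ enter $\Sigma^{\mathrm{n}}$ at second order. Also $\int_p|G_<-\chi/\mathsf{D}|\leq C\Delta^2\int_p|p-p_*|^{-3}=\mathcal{O}(T_c^\lambda)$, as $\Delta=\mathcal{O}(T)$.

For a smooth function $\varphi$, consider $\int\varphi\,\chi/\mathsf{D}\,\dd e$ as a function of $\omega$. It has bounded variation, with a bound $C\|\varphi\|_{C^1}$. To see this, subtract the term in which $\varphi$ is frozen and $\mathsf{D}$ is linearized at $p_*$. That term can be integrated explicitly, and the difference has gradient $\mathcal{O}(|p-p_*|^{-1})$. So replacing the frequency sum by an integral costs $\mathcal{O}(T)$.

Each of these changes in a contraction affects $\Sigma^{\mathrm{n}}$ only through vertices of degree at least four, which have norm $\mathcal{O}(\lambda)$. Hence, with the extension given by the kernels of $V_J$, the function $\Sigma^{\mathrm{n}}$ solves
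\[
\Sigma^{\mathrm{n}}=\big(\mu_{\chi/(D-\chi\Sigma^{\mathrm{n}})}\ast V_J|_{h=0}\big)_2+\mathcal{O}(\lambda T_c^\lambda)
\]
in $C^2$, where the convolution is taken at zero temperature. The first term on the right is a contraction in $\Sigma^{\mathrm{n}}$, with constant $\mathcal{O}(\lambda)$ in $C^2$. Indeed, use $\mathsf{D}$ as a complex integration variable in each entry of the determinants. The singularity is then fixed, and the rest of the integrand is a Lipschitz function of $\Sigma^{\mathrm{n}}\in C^2$, at the price of one power of the weight.

The two functions $\Sigma^{\mathrm{n}}$, and hence the two zeros $e_*$, therefore differ by $\mathcal{O}(\lambda T_c^\lambda)$. We may take for $e_0$ the zero of $e-\Sigma_U^{\mathrm{n}}(0,e)$ at $\tau=\eta=1$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AR} A. Abdesselam and V. Rivasseau, Explicit fermionic tree expansions, \emph{Lett. Math. Phys.} \textbf{44} (1998) 77--88.

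\bibitem{BCS} J. Bardeen, L. N. Cooper and J. R. Schrieffer, Theory of superconductivity, \emph{Phys. Rev.} \textbf{108} (1957) 1175--1204.

\bibitem{BGM} G. Benfatto, A. Giuliani and V. Mastropietro, Fermi liquid behavior in the 2D Hubbard model at low temperatures, \emph{Ann. Henri Poincar\'e} \textbf{7} (2006) 809--898.

\bibitem{BPmem} J.-B. Bru and W. de Siqueira Pedra, Non--cooperative equilibria of Fermi systems with long range interactions, \emph{Mem. Amer. Math. Soc.} \textbf{224} (2013), no. 1052.

\bibitem{BP} J.-B. Bru and W. de Siqueira Pedra, Universal bounds for large determinants from non--commutative H\"older inequalities in fermionic constructive quantum field theory, \emph{Math. Models Methods Appl. Sci.} \textbf{27} (2017) 1963--1992.

\bibitem{DMR} M. Disertori, J. Magnen and V. Rivasseau, Interacting Fermi liquid in three dimensions at finite temperature. Part I: Convergent contributions, \emph{Ann. Henri Poincar\'e} \textbf{2} (2001) 733--806.

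\bibitem{DR} M. Disertori and V. Rivasseau, Interacting Fermi liquid in two dimensions at finite temperature, Parts I and II, \emph{Commun. Math. Phys.} \textbf{215} (2000) 251--290, 291--341.

\bibitem{FKT} J. Feldman, H. Kn\"orrer and E. Trubowitz, A two dimensional Fermi liquid. Part 1: Overview, \emph{Commun. Math. Phys.} \textbf{247} (2004) 1--47.

\bibitem{FMRT} J. Feldman, J. Magnen, V. Rivasseau and E. Trubowitz, An infinite volume expansion for many fermion Green's functions, \emph{Helv. Phys. Acta} \textbf{65} (1992) 679--721.

\bibitem{FMRT2} J. Feldman, J. Magnen, V. Rivasseau and E. Trubowitz, Two dimensional many fermion systems as vector models, \emph{Europhys. Lett.} \textbf{24} (1993) 521--526.

\bibitem{FT} J. Feldman and E. Trubowitz, The flow of an electron--phonon system to the superconducting state, \emph{Helv. Phys. Acta} \textbf{64} (1991) 213--357.

\bibitem{HS} C. Hainzl and R. Seiringer, The Bardeen--Cooper--Schrieffer functional of superconductivity and its mathematical properties, \emph{J. Math. Phys.} \textbf{57} (2016) 021101.

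\bibitem{LS} E. H. Lieb and A. D. Sokal, A general Lee--Yang theorem for one--component and multicomponent ferromagnets, \emph{Commun. Math. Phys.} \textbf{80} (1981) 153--179.

\bibitem{RMZT} C. Rayudu, T. Misawa, A. Zhao and J. Takahashi, Lee--Yang theorem for fermions, arXiv:2609.23942 (2026).

\bibitem{Sal} M. Salmhofer, Continuous renormalization for fermions and Fermi liquid theory, \emph{Commun. Math. Phys.} \textbf{194} (1998) 249--295.

\bibitem{SW} M. Salmhofer and C. Wieczerkowski, Positivity and convergence in fermionic quantum field theory, \emph{J. Stat. Phys.} \textbf{99} (2000) 557--586.

\end{thebibliography}

\end{document}
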